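\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\Prob}{\mathop{\mathrm{Prob}}\nolimits}
\newcommand{\E}{\mathop{\mathsf{E}}\nolimits}
\newcommand{\SX}{\mathsf{S}_X}
\newcommand{\SY}{\mathsf{S}_Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\df}[1]{\emph{#1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Compatible sequences percolate at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two 0-1 sequences are compatible if 0's can be deleted from them so that they never show a 1 in the same place. Let them be independent and i.i.d., with density $p$ of 1's in the first and density $q$ of 0's in the second. We prove that for every sufficiently small $q$ the phase transition in $p$ is discontinuous: at the critical density the sequences are compatible with probability close to 1, and above it with probability 0. The critical density is asymptotic to $q/(2\log(1/q))$. Thus, contrary to an expectation of G\'acs, a small ratio $p/q$ does not guarantee compatibility. At the critical point, the power law for the blocking distance gives way to a logarithmic law. The proof shows that the walls of this percolation obey, up to small errors, the Derrida--Retaux equation.
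\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

Call two infinite 0-1 sequences \df{compatible} if one can delete 0's from each so that the two remaining infinite sequences never have a 1 in the same position. Winkler asked whether two independent i.i.d.\ sequences can be compatible. G\'acs~\cite{G04} proved that they are, with positive probability, when 1's are rare enough. Basu and Sly~\cite{BS} gave a second proof. Both proofs work far inside the compatible phase and say nothing about the transition out of it, which is the subject of this paper.

As in the last section of~\cite{G04}, we allow the two densities to differ. Let $X,Y$ be independent i.i.d.\ sequences with
\[
 \Prob\{X(i)=1\}=p,\qquad \Prob\{Y(i)=0\}=q .
\]
For fixed $q$, let $\theta(p)$ be the probability that they are compatible, and let $p_c=\sup\{p:\theta(p)>0\}$.

\begin{theorem}[Main]\label{t.main}
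For every $\eps>0$ the following holds for all sufficiently small $q$.
\begin{enumerate}[\upshape (a)]
\item $\displaystyle (1-\eps)\frac{q}{2\log(1/q)}\le p_c\le(1+\eps)\frac{q}{2\log(1/q)}$.
\item $\theta(p_c)\ge 1-\eps$. So $\theta$ jumps at $p_c$ from nearly $1$ to $0$.
\end{enumerate}
\end{theorem}

G\'acs expected compatibility whenever $p/q$ is small. Part (a) shows that no bound on $p/q$ alone suffices. Part (b) contrasts with independent oriented percolation, which dies out at its critical point~\cite{BG}. To my knowledge it is the first result on the critical behavior of compatible sequences. The theorem does not cover equal densities $p=1-q$; see Section~\ref{s.concl}.

\subsection{A percolation}

Write $Y=0^{N(0)}\,1\,0^{N(1)}\,1\cdots$. The $N(y)$ are independent, with $\Prob\{N(y)\ge j\}=q^j$. We extend $X$ and $N$ to all integer indices. A \df{path} over $[a,b]$ is an integer function $\gamma$ with the following properties:
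\begin{enumerate}[--]
\item $\gamma(x+1)-\gamma(x)\in\{0,1\}$, and this increment is $0$ if $X(x)=1$;
\item for each height $y$, at most $N(y)$ columns $x\in[a,b)$ have $X(x)=1$ and $\gamma(x)=y$.
\end{enumerate}
A rising step matches a 0 of $X$ with a 1 of $Y$. A horizontal step either deletes a 0 of $X$ or matches a 1 of $X$ with a 0 of $Y$. Let $R$ be the supremum of the $n$ for which some path over $[0,n]$ starts at height $0$. Up to a null event, $X$ and $Y$ are compatible if and only if $R=\infty$.

Call an event \df{favorable} if it is decreasing in $X$ and increasing in $N$. Any event asserting the existence of certain paths is favorable. By the Harris inequality, favorable events are positively correlated, also when $X$ or $Y$ is given. Each $\Prob\{R\ge n\}$ is a nonincreasing polynomial in $p$. Hence $\theta$ is nonincreasing and left-continuous.

\subsection{Logarithmic behavior}

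In the regime of~\cite{G04}, the probability of being blocked far away decays like a power of the distance. At the critical point it decays much more slowly.

\begin{theorem}\label{t.log}
For every $\eps>0$ and all sufficiently small $q$, at $p=p_c$ we have
\[
 \Prob\{n\le R<\infty\}\le(\log n)^{-1+\eps}\ \text{ for large } n,
 \qquad \E[\log^+R;\,R<\infty]=\infty .
\]
\end{theorem}

The second statement shows that the exponent $-1+\eps$ cannot be replaced by any number below $-1$.

\section{Outline of the proof}

\subsection{Renormalization}

This subsection is informal. When $p\ll q$, the 1's of $X$ are isolated obstacles, and between them a path may take any slope in $[0,1]$. Call a stretch of $X$ a wall of strength $H$ if it can be passed at one height out of $H$. Two walls of strengths $H_1,H_2$ at distance $d\ll H_1,H_2$ act as one wall of strength $H_1H_2/d$, since a hole in the first gives access to $d$ heights at the second.

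At scale $\ell=e^\tau$, give a wall the rank $r=\log(H/\ell)$. Let $f(r)$ be the density of walls of rank $r$, each counted with weight $H$. As $\tau$ grows, ranks decrease, walls of rank $0$ stop mattering, and pairs at distance $\ell$ merge:
\begin{equation}\label{e.DR}
 \partial_\tau f=\partial_r f+f*f\qquad(r>0).
\end{equation}
This is the equation of Derrida and Retaux~\cite{DR}. The moments $m_0=\int f$ and $m_1=\int rf$ satisfy $\partial_\tau m_1=m_0(2m_1-1)$. If $m_1>1/2$, the solution blows up. If $m_1\le1/2$, then $m_0$ decays, and only a small total weight ever reaches rank $0$. The second case includes equality, which is the source of the jump. Initially $f$ is a mass $p/q$ at rank $\log(1/q)$, which gives the value of $p_c$.

\subsection{Application to our case}

A \df{crossing} of an interval $I$ of columns is a path over it. Let $\nu_I(d)$ be the probability, given $X$, that no crossing of $I$ starts at a height in $[0,d)$. By the Harris inequality $\nu_I$ is supermultiplicative, so the \df{hole rate}
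\[
 h(I)=\lim_{d\to\infty}-d^{-1}\log\nu_I(d)
\]
exists and is the infimum over $d$. Crossings that start in windows at distance $|I|$ use disjoint sets of heights. Therefore
\begin{equation}\label{e.h}
 e^{-(d+|I|)h(I)}\le\nu_I(d)\le e^{-d\,h(I)} .
\end{equation}
The rate decreases when $I$ grows. It is infinite if $I$ has no 1's, and at least $q^j$ if $I$ has $j$ of them. Put
\[
 Z_\ell=\frac1{\ell\,h([0,\ell))},\qquad u_z(\ell)=\Prob\{Z_\ell>z\},\qquad
 \mu_z(\ell)=\E\bigl[Z_\ell\log^+(Z_\ell/z)\bigr].
\]
Cutting an interval into $k$ parts gives
\begin{equation}\label{e.cut}
 u_z(k\ell)\ge\tfrac12\min\bigl\{1,\;k\Prob\{Z_\ell>kz\}\bigr\}.
\end{equation}
Call $[\ell,2\ell)$ \df{$z$-strong} if $1/(\ell h([\ell,2\ell)))>z$. In that case, by~\eqref{e.h}, a crossing of it starts at a height in $[0,\ell]$ with conditional probability at most $3/z$.

The first of our two lemmas holds for all densities.

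\begin{lemma}[Threshold]\label{l.threshold}
For every $\eta>0$ there is a $z$ such that, whenever $p,q\in(0,1)$ and $\theta>0$, we have $\mu_z(\ell)\le\frac12+\eta$ for all $\ell$.
\end{lemma}

\begin{lemma}[Main]\label{l.main}
Let $0<\eps<1/10$, let $q$ be sufficiently small, and let $p<0.6\,q/\log(1/q)$.
\begin{enumerate}[\upshape 1.]
\item If $p\le(1-\eps)q/(2\log(1/q))$, then $\theta(p)>0$.
\item If $\theta(p)>0$, then $\theta(p)\ge1-\eps$, and $\Prob\{n\le R<\infty\}\le(\log n)^{-1+\eps}$ for large $n$.
\item If $\theta(p)>0$ and $p=p_c$, then $\limsup_\ell\mu_z(\ell)\ge1/3$ for every $z\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.log}]
We may assume $\eps<1/10$. A single 1 has hole rate $-\log(1-q)\sim q$. So Lemma~\ref{l.threshold} with $\ell=1$ gives the upper bound on $p_c$. Part 1 of Lemma~\ref{l.main} gives the lower bound. By part 2 we have $\theta\ge1-\eps$ below $p_c$, hence also at $p_c$ by left-continuity. Part 2 then gives the first statement of Theorem~\ref{t.log}.

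Take $p=p_c$ and $z=12$. The event $R\ge\ell$ is independent of the letters of $X$ in $[\ell,2\ell)$. Hence
\[
 \Prob\{\ell\le R<2\ell\}\ge(\theta-3/z)\,u_z(\ell)\ge u_z(\ell)/2 .
\]
In particular $u_z(\ell)\to0$. For large $\ell$, inequality~\eqref{e.cut} now yields
\[
 \E[\log_2R;\,\ell\le R<\infty]\ge\frac14\sum_{j\ge1}j2^j\Prob\{Z_\ell>2^jz\}
 \ge\frac{\mu_z(\ell)-2z\,u_z(\ell)}{16z}.
\]
By part 3 the right side does not tend to $0$, so $\E[\log^+R;R<\infty]=\infty$.
\end{proof}

\subsection{The rest of the paper}

Section~\ref{s.threshold} proves Lemma~\ref{l.threshold}. Sections~\ref{s.walls} and~\ref{s.scale} define a sequence of levels. Section~\ref{s.bounds} shows that their walls satisfy~\eqref{e.DR} as an approximate upper bound. Section~\ref{s.functions} analyzes this bound and proves Lemma~\ref{l.main}. One geometric proof is postponed to Section~\ref{s.track}.

The lower bound of Section~\ref{s.threshold} and the upper bound of Section~\ref{s.bounds} must have almost the same coefficient in front of $f*f$. This dictates two features of the construction. First, the strength of a wall in $X$ is defined by its exact hole rate, so that estimates do not accumulate errors. Second, the range of usable slopes must stay close to $[0,1]$, so we charge it for the average number of obstacles and not for the worst case. Walls in $Y$ are far rarer, and crude bounds suffice for them.

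\section{Too many walls block every path}\label{s.threshold}

\begin{lemma}\label{l.pair}
For every $\eta>0$ there is an $\eta'>0$ with the following property. Let $I_1,I_2$ be disjoint intervals with convex hull $I$, and suppose $|I|h(I_i)\le\eta'$ for $i=1,2$. Then $h(I)\le(1+\eta)|I|h(I_1)h(I_2)$.
\end{lemma}

\begin{proof}
Let $I_1$ be the left interval and $T=\lceil|I|/\sqrt{\eta'}\,\rceil$. The \df{finish} of a crossing of $I_1$ is the pair $(y,k)$, where $y$ is its last height and $k$ is the number of 1's it passes at that height. Order finishes lexicographically. Put $y_0=-1$. Let $(y_j,k_j)$ be the first finish of a crossing of $I_1$ that starts at a height in $(y_{j-1},T)$, if there is one.

These are stopping positions for reading $Y$. Given the past, $N(y_j)-k_j$, $N(y_j+1),\dots$ have the original law. By~\eqref{e.h}, the $j$th finish exists with probability at most $\alpha^j$, where $\alpha=(T+|I|)h(I_1)$.

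Suppose that a crossing of $I$ starts at a height $y\in[0,T)$. Choose $j$ with $y_{j-1}<y\le y_j$. The part over $I_1$ finishes no earlier than $(y_j,k_j)$, so the part over $I_2$ uses only later letters of $Y$. As $I_1$ contains a 1, that part starts at one of the $|I|-|I_2|$ heights beginning with $y_j$. This has conditional probability at most $|I|h(I_2)$. Hence
\[
 1-e^{-Th(I)}\le\frac{\alpha}{1-\alpha}\,|I|h(I_2).
\]
When $\eta'$ is small, so are $\alpha$ and $|I|/T$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.threshold}]
Let $\eta\le1/10$. Choose an integer $k$ large in terms of $\eta$, then $z$ large in terms of $\eta$ and $k$. Put $\tau=\log k$. We assume $\mu_z(\ell)>\frac12+3\eta$ and prove $\theta=0$.

Let $\ell_n=k^n\ell$, and define measures $\Gamma_n$ on $(0,\infty)$ by
\[
 \Gamma_n(\phi)=\E\bigl[Z_{\ell_n}\,\phi(\log(Z_{\ell_n}/z));\ Z_{\ell_n}>z\bigr].
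\]
Write $m_n=\Gamma_n(1)$, so that $u_z(\ell_n)\le m_n/z$. Cut $[0,\ell_{n+1})$ into $k$ blocks, with independent values $Z^1,\dots,Z^k$ distributed like $Z_{\ell_n}$. Then $Z_{\ell_{n+1}}\ge Z^i/k$ for each $i$. If $i<j$ and $Z^i,Z^j>z$, then Lemma~\ref{l.pair} gives
\[
 Z_{\ell_{n+1}}\ge\frac{(1-\eta)Z^iZ^j}{k(j-i+1)}\ge z\cdot\frac{Z^i}{z}\cdot\frac{Z^j}{z}.
\]
Also $\sum_{i<j}1/(k(j-i+1))\ge\tau-2$. Consider the disjoint events that exactly one given block, or exactly two given blocks, exceed $z$. For nondecreasing $\phi\ge0$ vanishing on $(-\infty,0]$, they give
\begin{equation}\label{e.lower}
 \Gamma_{n+1}(\phi)\ge\Bigl(1-\frac{km_n}z\Bigr)\Bigl[\Gamma_n\bigl(\phi(\cdot-\tau)\bigr)+(1-2\eta)\tau\,(\Gamma_n*\Gamma_n)(\phi)\Bigr].
\end{equation}

We claim that $\inf_n m_n>0$. First suppose $m_n>1$. Retain each block independently with probability $1/m_n$ and count only retained blocks. The same argument gives $m_{n+1}\ge(1-k/z)(1-2\eta)\tau>1$, and so on for all later $n$.

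We may therefore assume that $m_n\le1$ for all $n$. Take $\phi(r)=(1-e^{-sr})/s$ for $r>0$, and $a_n=\Gamma_n(\phi)$. Choose $s$ so small that $a_0\ge\frac12+3\eta$ and $e^{s\tau}\le1+\eta$. Dropping the index $n$, we have $\Gamma(e^{-sr})=m-sa\ge0$. Hence
\[
 \Gamma(\phi(\cdot-\tau))\ge a-(1+\eta)\tau(m-sa),\qquad
 (\Gamma*\Gamma)(\phi)=2a(m-sa)+sa^2 .
\]
If $a\ge\frac12+3\eta$, then $2(1-2\eta)a-(1+\eta)\ge2\eta a$. So the square bracket in~\eqref{e.lower} is at least $a(1+2\eta\tau m)$. Since $z$ is large and $m\le1$, we obtain $a_{n+1}\ge a_n$. Thus $m_n\ge sa_n\ge s/2$ for all $n$, which proves the claim.

It follows that $\sum_nu_z(\ell_n)=\infty$. Indeed, otherwise~\eqref{e.cut} would give, for large $n$,
\[
 \sum_{j\ge0}u_z(\ell_{n+j})\ge\frac12\sum_{j\ge0}k^j\Prob\{Z_{\ell_n}>k^jz\}\ge\frac{m_n}{2kz},
\]
while the left side tends to $0$. So almost surely infinitely many of the disjoint intervals $[\ell_n,2\ell_n)$ are $z$-strong.

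The height of an infinite path tends to infinity. Hence, for any fixed $y$, such a path enters all but finitely many of these intervals at a height in $(y,\ell_n]$. It follows that
\[
 \Prob\{R=\infty\mid X,N(0),\dots,N(y)\}\le3/z<1 .
\]
By L\'evy's zero-one law, $\theta=0$.
\end{proof}

\section{Walls and holes}\label{s.walls}

\subsection{Joining paths}

\begin{lemma}\label{l.splice}
Let $\gamma,\gamma'$ be paths such that $\gamma-\gamma'$ has strictly opposite signs at $a$ and $b$. Then there is a path that agrees with $\gamma$ up to some point of $[a,b]$ and with $\gamma'$ from there on.
\end{lemma}

\begin{proof}
Take a maximal interval on which the paths agree and across which the sign changes. If they rise together in it, switch at that step. Otherwise they stay at one height, and the horizontal run of one path at that height contains the run of the other; switch anywhere in the interval. In both cases each horizontal run of the result lies within a run of $\gamma$ or of $\gamma'$.
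\end{proof}

Fix a \df{unit} $\ell$ and measure all distances in this unit. A \df{segment} is a line segment with endpoints in the grid $\ell\mathbb Z^2$. Its \df{length} is its horizontal length. It is a \df{$\sigma$-segment} if its slope lies in $[\sigma,1-\sigma]$. It is \df{followed} if some path over its columns stays within vertical distance 1 of it.

\begin{lemma}[Joining]\label{l.join}
There is an absolute integer $D\ge100$ with the following property. Let $\sigma\le1/4$ and $L\ge D$. Let $\gamma$ be a path ending at $P=(a,\alpha)$ and $\gamma'$ a path starting at $P'=(b,\alpha')$, each of length at least $D$, and put $d=b-a$. Assume that
\[
 \sigma d+D+Dd/L\le\alpha'-\alpha\le(1-\sigma)d-D-Dd/L .
\]
Assume also that every $\sigma$-segment of length at most $L$ lying within distance $D$ of $PP'$ is followed. Then some path agrees with $\gamma$ up to $a-D$, agrees with $\gamma'$ from $b+D$ on, and in between stays within vertical distance $3D$ of the line $PP'$.
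\end{lemma}

We call $PP'$ a \df{joint}.

\begin{proof}
Let $d_0$ be a large absolute constant. First consider two paths with $d_0-1\le d\le2d_0+1$ and $|\alpha'-\alpha-d/2|\le10$. Take the chord of $\gamma$ over $[a-40,a]$. Through a grid point nearest its midpoint draw a line of slope $3/4$ if the chord has slope at most $1/2$, and of slope $1/4$ otherwise. A path following this line crosses $\gamma$ over $[a-40,a]$ in the sense of Lemma~\ref{l.splice}. Do the same for $\gamma'$ over $[b,b+40]$.

If the two lines have different slopes, the paths following them cross over $[a,b]$. If the slopes are equal, take a third line, of the other slope, through a grid point nearest the midpoint of $PP'$. A path following it crosses the first path in the first half of $[a,b]$ and the second path in the second half. Lemma~\ref{l.splice} joins $\gamma$ to $\gamma'$, using only segments of length at most $3d_0$.

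In general, cut $PP'$ into $\lceil d/L\rceil$ equal parts. The rise of each part is at least $D/2$ away from the limits set by the slopes $\sigma$ and $1-\sigma$. Move the left end of each part by $(d_0,d_0/2)$ and its right end by $-(d_0,d_0/2)$, and round to the grid. If $D$ is large compared with $d_0$, we get $\sigma$-segments of lengths between $80$ and $L$. Join the paths following them to each other, and to $\gamma$ and $\gamma'$, by the first case.
\end{proof}

\subsection{Levels}

Fix $\eps<1/10$ and put
\[
 \delta=\min\{10^{-8},\eps/20\},\quad L=\lceil D/\delta\rceil,\quad M=10L,\quad A=10^{13},\quad \beta=\lceil22000/\eps\rceil .
\]
The letter $C$ denotes constants that depend only on $\eps$. A \df{level} has a unit $\ell$, a slope bound $\sigma$, and a parameter $\om$, which is always assumed sufficiently small in terms of $\eps$. It determines
\[
 t=\lfloor\om^{-\eps/2000}\rfloor,\qquad K=t^{100},\qquad\tau=\log K .
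\]
Thus $K^{20}\le\om^{-\eps}$ and $t^{-\beta}\le\om^{10}$.

The grid cuts the columns into \df{$X$-blocks} and the heights into \df{$Y$-blocks}. Some blocks are marked \df{spoiled}, by a shift-invariant rule that looks only at the letters of the same sequence within two blocks.

The \df{cell} at a grid point is \df{open} if all $\delta$-segments of length at most $L$ starting there are followed. It belongs to the $X$-block and the $Y$-block that begin there. An $X$-block is \df{bad} if it is spoiled, or if a cell belonging to it is closed with probability more than $\om^{10}$ given $X$. A $Y$-block is bad if it is spoiled, or if such a cell is closed with probability more than $\om^{1/2}$ given $Y$. Other blocks are \df{good}. Badness depends only on the letters within $L+1$ blocks.

A \df{barrier} is a finite interval $w$ of blocks that begins and ends with a bad block, contains no $100M$ consecutive good blocks, and has $M$ good blocks on either side. Its \df{extent} $\bar w$ includes these two margins. It is a \df{wall} if it has $100M$ good blocks on either side. It is \df{simple} if $|w|\le M$. Good blocks will always have probability close to 1, so almost surely each bad block lies in exactly one wall.

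The \df{strength} and \df{rank} of an $X$-barrier are
\[
 Z=\Bigl(\frac1{\ell h(\bar w)}-1000M\Bigr)_+,\qquad r=\log^+Z .
\]
The strength $H$ of a $Y$-barrier is the inverse of the probability, given $Y$, that a fixed segment of slope $1/2$ spanning $\bar w$ is followed. A barrier is \df{light} if its length and its strength are both at most $t$.

The presence of a barrier at a given place, and its strength, depend only on the letters within $2M$ blocks. So when we bound expectations involving several distinct walls, we may replace them by barriers and use independence. The division of labor between walls and barriers is taken from~\cite{G04}.

\subsection{Conditions on a level}

Let $\SX[\Psi]$ be the expected sum of $\Psi$ over the $X$-barriers that start at block $0$, and define $\SY$ similarly. Put $\Lambda(z)=(1+z)(1+\om\log(1+z))$ and
\begin{gather*}
 F(\phi)=\SX[Z\phi(r)],\qquad m_0=F(1),\qquad m_1=F(r),\qquad v=\SX[1;\,Z>t],\\
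 U=\SX\bigl[e^{|w|}\Lambda(Z);\,|w|>M\bigr],\qquad V=\SY\bigl[e^{|w|}H^\beta\bigr].
\end{gather*}
We regard $F$ as a measure on the ranks. Let $u$ be the probability that a given $X$-block is bad. At most one simple barrier starts at a given block, so $\SX[1;|w|\le M]\le u$.

A \df{trap} is a $\sigma$-segment of length at most $\om^{-3}$ that has no spoiled $X$-block under it and is not followed.

\begin{condition}\label{c.reg}
A level is \df{regular} if the following hold.
\begin{enumerate}[\upshape 1.]
\item Any given segment is a trap with probability at most $\om^{41}$.
\item $V\le\om^{40}$, \ $U\le\om^{3/2}$, \ $u\le K^2\om$.
\item $m_0\le A\om$, \ $m_1\le1$, \ $\delta/2\le\sigma\le0.9\,\delta$.
\end{enumerate}
\end{condition}

\df{Level $0$} has $\ell=1$, $\sigma=\delta/2$ and $\om=1/\log(1/q)$. Its spoiled $X$-blocks are the 1's, and no $Y$-block is spoiled.

\begin{lemma}\label{l.base}
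If $q$ is small and $p<0.6\,q\om$, then level $0$ is regular, with $m_0<\om$ and $m_1\le p/(q\om)+C\om$.
\end{lemma}

\begin{proof}
Every $\sigma$-segment over 0's is followed. Hence there are no traps and no bad $Y$-blocks, and each bad $X$-block is within $L$ of a 1. So $u\le Cp$. A barrier containing $j$ ones has length at most $Cj$ and strength at most $q^{-j}$. If $j=1$, it is simple and is the only such barrier containing that 1. For $j\ge2$ there are at most $C^j$ arrangements. Therefore
\[
 m_0\le\frac pq+\sum_{j\ge2}\Bigl(\frac{Cp}q\Bigr)^j,\qquad
 \om m_1\le\frac pq+\sum_{j\ge2}j\Bigl(\frac{Cp}q\Bigr)^j,\qquad
 U\le\sum_{j\ge2}\Bigl(\frac{Cp}q\Bigr)^j. \qedhere
\]
\end{proof}

The next lemma lets us apply Lemma~\ref{l.threshold} to a level.

\begin{lemma}\label{l.compare}
Suppose that a level satisfies Condition~\ref{c.reg}, except that $m_1$ is only known to be finite. For fixed $z\ge1$ we have $\mu_z(K\ell)\ge(1-o(1))m_1-o(1)$, uniformly as $\om\to0$.
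\end{lemma}

\begin{proof}
A barrier that is not a simple wall is contained in a non-simple wall $w$ of at least the same strength. Such a $w$ contains at most $|w|^2\le e^{|w|}$ barriers. So these barriers contribute at most $U/\om\le\om^{1/2}$ to $m_1$.

A simple wall whose extent lies in the first $K$ blocks forces $Z_{K\ell}\ge Z/K$. Sum over these walls, and subtract the terms in which a second simple wall is present. This gives
\[
 \mu_z(K\ell)\ge(1-3M/K)\bigl(m_1-\om^{1/2}-(\tau+\log z)m_0\bigr)-Ku\,m_1 . \qedhere
\]
\end{proof}

\section{The scaled-up structure}\label{s.scale}

Given a level, we mark the quantities of the next one by a star and call its blocks \df{new}. Put
\[
 \ell^*=K\ell,\qquad\sigma^*=\sigma+Ku+\om^2,\qquad\om^*\in\{\om,\om/2\}.
\]
The choice of $\om^*$ is made in Section~\ref{s.functions}. The \df{triple} of a new block consists of the block and its two neighbors. A new block is spoiled if its triple meets two old walls, or meets an old wall that is not light. This depends only on the letters within two new blocks. If the old level is regular, then $\sigma^*\le\delta$.

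\begin{lemma}[Tracking]\label{l.track}
If a level is regular, then the next level satisfies part 1 of Condition~\ref{c.reg}.
\end{lemma}

The proof is in Section~\ref{s.track}. It uses Lemmas~\ref{l.X} and~\ref{l.Y} below, which do not depend on it.

\begin{lemma}[Scale-up]\label{l.step}
If a level is regular, then the next level satisfies parts 1 and 2 of Condition~\ref{c.reg}. Moreover, with $e=K^8(u+\om^{3/2})$,
\begin{align}
 u^*&\le K^2v+K^7\om^2,\label{e.u}\\
 m_0^*&\le m_0-v+2\tau m_0^2+\om e,\label{e.m0}\\
 F^*(\phi)&\le F(\phi)-\tau F(\phi')+(1+10\delta)\tau\,(F*F)(\phi)+3e\label{e.F}
\end{align}
for every smooth concave $\phi$ on $[0,\infty)$ with $\phi(0)=0$ and $0\le\phi'\le2$.
\end{lemma}

\section{Emerging and compound barriers}\label{s.bounds}

In this section the old level is regular, and distances are in old blocks unless we say otherwise.

\subsection{Crossing several walls}

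Call an interval of blocks \df{clean} if its first and last $100M$ blocks are good.

\begin{lemma}\label{l.X}
Let $I$ be a clean interval of $X$-blocks. Let $w_1,\dots,w_j$ be the walls in it, with strengths $Z_i$, and write $g=1/(\ell h(I))$.
\begin{enumerate}[\upshape (a)]
\item We have $g\le C|I|\,2^{|I|/K}\prod_iC|w_i|(1+Z_i)$.
\item If $|I|\le200MK$ and $j=1$, then $g\le(1+\om^2)Z_1+900MK$.
\item If $|I|\le200MK$, $j=2$, and the extents are at distance $d$, then
\[
 g\le(1+7\delta)Z_1Z_2/d+CK(1+Z_1+Z_2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All probabilities are conditional on $X$. We cross each extent by some path, and follow a segment of slope $1/2$ and length $4D$ at each end of $I$. We connect these pieces by Lemma~\ref{l.join} with $\sigma=\delta$. Because of the margins, this needs only cells that belong to good $X$-blocks. Write $Z_i'=Z_i+1000M$, so that $Z_i'\ge1/(\ell h(\bar w_i))$.

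(a) By~\eqref{e.h}, a crossing of $\bar w_i$ starts in a given $Y$-block with probability at least $1/(1+Z_i')$. Prescribing also the most likely block for its end costs a factor $C|w_i|$. Place these events so that all joints have slope $1/2$, up to a bounded error in height. At most $C|I|$ cells are needed. By the Harris inequality, a crossing of $I$ starts within distance 1 of a given height with probability at least
\[
 (1-\om^{10})^{C|I|}\prod_i\bigl(C|w_i|(1+Z_i)\bigr)^{-1}.
\]
Now apply~\eqref{e.h}.

For (b) and (c), take $T\le K\om^{-3}+1$. With probability at least $1-\om^6$, all cells over the good blocks of $I$ at heights within $T+3|I|$ of $0$ are open. Suppose that a favorable event of probability $\pi$ provides suitable crossings of the extents, the first one starting in $[0,T)$. Together with the open cells it gives a crossing of $I$ starting in $[-|I|,T+|I|)$. By the Harris inequality and~\eqref{e.h},
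\begin{equation}\label{e.g}
 g\le\frac{T+3|I|}{-\log\bigl(1-(1-\om^6)\pi\bigr)} .
\end{equation}

(b) Take $T=\lceil\min\{Z_1',K\om^{-3}\}\rceil$. Then $\pi\ge1-e^{-T/Z_1'}$, and the denominator in~\eqref{e.g} is at least $(1-4\om^6)T/Z_1'$. Since $Z_1'/T\le1+\om^3Z_1'/K$, we get $g\le(1+\om^2)Z_1'+4|I|$.

(c) Take $T=\lceil3|I|/\delta\rceil$. Let $y$ be the least final height of a crossing of $\bar w_1$ that starts in $[0,T)$. Its value is determined by the $N(y')$ with $y'\le y$. This crossing can be joined to any crossing of $\bar w_2$ that starts in $[y+2\delta d+D,\ y+(1-2\delta)d-D]$. As $d\ge98M$, this window has length at least $(1-5\delta)d$. Using $1-e^{-x}\ge x/(1+x)$ twice, we obtain
\[
 \frac1\pi\le\Bigl(1+\frac{Z_1'}T\Bigr)\Bigl(1+\frac{Z_2'}{(1-5\delta)d}\Bigr).
\]
Substitute this in~\eqref{e.g}, whose denominator is at least $(1-\om^6)\pi$.
\end{proof}

\begin{lemma}\label{l.Y}
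Let $J$ be a clean interval of $Y$-blocks, containing walls $w_1,\dots,w_j$ of strengths $H_i$. Let $S$ be a segment of slope $1/2$ spanning $J$. Condition on $Y$.
\begin{enumerate}[\upshape (a)]
\item With probability at least $(1-\om^{1/2})^{C|J|}\prod_iH_i^{-1}$, some path runs along $S$ within distance $4D$.
\item Suppose $|J|\le200MK$, $j=1$ and $|w_1|\le\sqrt K$. With probability at least $\frac14\min\{1,K^{1/3}/H_1\}$, some path runs within $4D$ along a horizontal translate of $S$ by at most $K^{0.9}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Require that the part of $S$ spanning each $\bar w_i$ be followed. Require also that the cells near the rest of $S$, in good blocks of $J$, be open. Apply Lemma~\ref{l.join} and the Harris inequality.

(b) Try $\lceil K^{1/3}\rceil$ translates whose parts spanning $\bar w_1$ use disjoint columns. These trials are independent. The $CK^2$ cells needed for all of them are open with probability at least $1/2$. Apply the Harris inequality again.
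\end{proof}

\subsection{Proof of Lemma~\ref{l.step}}

\emph{Bad blocks.} Suppose that a new $X$-block is spoiled. Then its triple contains two bad old blocks at distance at least $100M$, or meets a wall longer than $t$, or meets a shorter wall with $Z>t$. This has probability at most $(3Ku)^2+CKe^{-t/2}+4Kv$.

A new cell can be closed only if one of the $L$ new $X$-blocks under it is spoiled, or one of its $C$ segments is a trap. Lemma~\ref{l.track} and Markov's inequality give
\begin{equation}\label{e.emerg}
 \Prob\{\text{block $i$ is bad, and none of the blocks $i,\dots,i+L$ is spoiled}\}\le C\om^{31}
\end{equation}
for new $X$-blocks. This proves~\eqref{e.u}. Since $v\le m_0/t$, it also gives $u^*\le K^2\om/2\le(K^*)^2\om^*$.

In particular $Lu^*\le(\om^*)^{1/2}/2$. So, by Markov's inequality again, a new $Y$-block is bad without being spoiled with probability at most $C\om^{40.5}$. It is spoiled with probability at most $CKV$.

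\smallskip
\emph{Decomposition of a new barrier.} Let $w^*$ be a new barrier, in $X$ or in $Y$. The end blocks of its extent are not spoiled. So we can enlarge the extent on each side, by between $K/10$ and $K/2$ old blocks, to a clean interval $I$. Call the old walls in $I$ the \df{parts} of $w^*$.

Among the bad blocks of $w^*$ that are more than $2L$ new blocks away from all parts, choose a maximal family with mutual distances at least $4L$. Call its members \df{emerging}. No block within $L$ of an emerging block is spoiled, so it satisfies the event in~\eqref{e.emerg}, or its analogue for $Y$. That event depends only on the letters within $L+2$ new blocks.

The parts and the emerging blocks are the \df{objects} of $w^*$. Their defining events depend on disjoint sets of letters. Every bad block of $w^*$ is within $4L$ new blocks of an object. So consecutive objects are at most $CK$ old blocks apart. If there are $k$ objects, then the length of $w^*$ in new blocks satisfies
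\[
 |w^*|\le Ck+K^{-1}\sum_i|w_i| ,
\]
where the sum is over the parts. If the only object is a part of length at most $\sqrt K$, then $w^*$ is simple. In that case, and also if the objects are two simple parts, we have $|I|\le200MK$.

\smallskip
\emph{A crude bound.} Write $\Psi(w)$ for $e^{|w|}\Lambda(Z)$ in $X$, and for $e^{|w|}H^\beta$ in $Y$. We have $\Lambda(z)\le(1+z)^2$, and $\Lambda$ is submultiplicative as a function of $1+z$. So Lemmas~\ref{l.X}(a) and~\ref{l.Y}(a), with the bound on $|w^*|$, give
\begin{equation}\label{e.crude}
 \Psi^*(w^*)\le C^k\prod_ie^{-|w_i|/2}\,\Psi(w_i).
\end{equation}
Now sum over the barriers $w^*$ that start at block $0$. Each object has at most $CK$ possible positions, given the previous one. The objects leave at most $C$ choices for the end of $w^*$. By independence, each object therefore contributes a factor $CK$ times its \df{weight}. The weights are bounded as follows.
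\begin{center}
\begin{tabular}{lll}
object & in $X$ & in $Y$\\ \hline
any part & $C(u+m_0+\om m_1)+U\le K^3\om$ & $V$\\
non-simple part & $U$ & $V$\\
part longer than $\sqrt K$ & $e^{-\sqrt K/2}$ & $e^{-\sqrt K/2}$\\
emerging block & $C\om^{31}$ & $C\om^{40.5}$
\end{tabular}
\end{center}

\smallskip
\emph{Barriers in $Y$.} Suppose that the only object is a part $w$ with $|w|\le\sqrt K$. Lemma~\ref{l.Y}(b) gives $\Psi^*\le C(1+H/K^{1/3})^\beta$. If $w$ is light, this is at most $C$, and the first block of $w^*$ is bad without being spoiled. Such barriers contribute at most $C\om^{40.5}$ to $V^*$. If $w$ is not light, then $\Psi^*\le Ct^{-\beta}\Psi(w)$, for a total of at most $CKt^{-\beta}V$. By the crude bound, all other barriers contribute at most $CK\om^{40.5}$. Hence $V^*\le(\om/2)^{40}$.

\smallskip
\emph{Barriers in $X$.} The crude bound gives $U^*\le K^9\om^2\le(\om/2)^{3/2}$. It also shows that the total $\Psi^*$-weight is at most $K^7\om^{5/2}$ outside the following two cases:
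\begin{enumerate}[(i)]
\item the only object is a part of length at most $\sqrt K$;
\item the objects are two simple parts.
\end{enumerate}
In these cases a part with $Z>t$ spoils the new blocks that it meets, and they belong to $w^*$. If all parts have $Z>t$, then they determine $w^*$: it runs from the first to the last bad block within $2L$ new blocks of them.

Let $\phi\ge0$ be nondecreasing and $\om$-Lipschitz, with $\phi(0)\le1$. Then $Z^*\phi(r^*)\le\Lambda(Z^*)$. In case (i), Lemma~\ref{l.X}(b) gives
\[
 KZ^*\le(1+\om^2)(Z-K)_+ .
\]
There are $K$ old blocks in a new one, so this case contributes to $F^*(\phi)$ at most
\[
 \SX\bigl[(Z-K)_+\,\phi((r-\tau)_+)\bigr]+C\om^3 .
\]
In case (ii), Lemma~\ref{l.X}(c) gives
\[
 Z^*\le\frac{(1+7\delta)Z_1Z_2}{Kd}+C(1+Z_1+Z_2),\qquad r^*\le r_1+r_2+C .
\]
If $Z_1\le t$ or $Z_2\le t$, the second term absorbs the first. Otherwise the parts determine $w^*$. Summing the first term over $K$ positions and over $d\le CK$ then gives at most $(1+10\delta)\tau(F*F)(\phi)+C\tau\om^3$. The second term contributes at most
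\[
 CK^2(u+\om^2)(u+\om)\le K^5(u\om+\om^3).
\]
Altogether,
\[
 F^*(\phi)\le\SX\bigl[(Z-K)_+\,\phi((r-\tau)_+)\bigr]+(1+10\delta)\tau(F*F)(\phi)+\om e .
\]
Taking $\phi=1$ gives~\eqref{e.m0}. For~\eqref{e.F}, apply this to $\om\phi/2$ and use $\phi(r-\tau)\le\phi(r)-\tau\phi'(r)$ for $r\ge\tau$. The barriers with $Z\le K$ have total strength at most $K(u+U)$, so they add an error of at most $2\tau K(u+U)\le e$. \qed

\section{The scale-up functions}\label{s.functions}

\subsection{Epochs}

We now fix the rule for $\om^*$: it is $\om/2$ if $m_0\le\om/4$, and $\om$ otherwise. An \df{epoch} is a maximal run of levels with the same $\om$.

\begin{lemma}\label{l.epoch}
Start this rule from a regular level with $m_0<\om$ and $\sigma\le0.8\,\delta$. Assume either that $\theta>0$, or that $m_1\le\frac12-6\delta$ at the starting level. Then all subsequent levels are regular, with $m_0\le A\om/2$ and $m_1\le\frac12+\delta$. The total increase of $\sigma$ is less than $0.1\,\delta$. Every epoch begins with $m_0<\om$, has at most $1+60/(\tau\om)$ levels, and satisfies
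\begin{equation}\label{e.sums}
 \sum u\le3K^7\om,\qquad\sum e\le2K^8\om^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on the level. Suppose that the levels of the current epoch constructed so far are regular, have $m_1\le\frac12+\delta$, and number at most $1+60/(\tau\om)\le1/\om$. The sums below run over these levels.

\emph{The errors.} Summing~\eqref{e.m0} gives $\sum v\le C\om+\om\sum e$. By~\eqref{e.u},
\[
 \sum u\le2K^7\om+K^2\om\sum e .
\]
Together with $\sum e\le K^8\sum u+K^8\om^{1/2}$, this gives~\eqref{e.sums}. The increase of $\sigma$ in the epoch is at most $K^9\om$. Since $\om$ halves between epochs, these bounds have small sums over all epochs.

\emph{The bound on $m_0$.} If the last level has $m_0\le\om/4$, then~\eqref{e.m0} gives $m_0^*<\om/2=\om^*$, and a new epoch starts. Otherwise $m_0>\om/4$ at all levels of the epoch so far. Put
\[
 s=\om/40,\qquad\xi(r)=1-e^{-sr},\qquad\phi=(2\xi+\xi^2)/s,\qquad T_k=F(\xi^k),\qquad g=1-F(\phi).
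\]
Then $\phi'=2(1-\xi^2)$. Writing $\xi_i=\xi(r_i)$, we have
\[
 \phi(r_1+r_2)=\phi(r_1)+\phi(r_2)-\bigl(2\xi_1\xi_2(\xi_1+\xi_2)-\xi_1^2\xi_2^2\bigr)/s .
\]
Integrate this, and use $(2T_1+T_2)/s=1-g$. The result is
\begin{equation}\label{e.identity}
 F(\phi')-(F*F)(\phi)=2(m_0-T_2)g-3T_2^2/s .
\end{equation}
Next, $2sr-s\phi=-2\log(1-\xi)-2\xi-\xi^2\ge\frac23\xi^3$. Therefore
\begin{equation}\label{e.T3}
 \frac{2T_3}{3s}\le2m_1-F(\phi)\le g+2\delta .
\end{equation}
Also $T_2\le T_1\le sm_1\le s$. By Cauchy--Schwarz, $T_2^2\le T_1T_3\le sT_3$. Hence $3T_2^2/s\le\frac92s(g+2\delta)$.

If $g\ge0$, then $(F*F)(\phi)\le2m_0F(\phi)\le2m_0$. Insert these bounds and $s\le m_0/10$ into~\eqref{e.F} and~\eqref{e.identity}:
\[
 g^*\ge g+\tau m_0(1.35\,g-21\delta)-3e .
\]
So, as long as $g\ge60\,\delta$,
\begin{equation}\label{e.growth}
 g^*\ge(1+\tau m_0)\,g-3e .
\end{equation}

At the first level of the epoch we have $g\ge6\cdot10^{-6}$. Indeed, if $T_1\le s/4$, then $g\ge1/4$. Otherwise H\"older's inequality and $m_0\le40s$ give $T_3\ge T_1^3/m_0^2\ge s/102400$, and~\eqref{e.T3} applies.

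Let $\Pi$ be the product of $1+\tau m_0$ over the levels so far. Since $\sum e$ is small, \eqref{e.growth} shows inductively that $g$ stays above $60\,\delta$ and that $g^*\ge3\cdot10^{-6}\,\Pi$. But $g^*\le1$, so $\Pi\le10^6$. As $m_0>\om/4$, the number of levels so far is at most $60/(\tau\om)$. Finally, \eqref{e.m0} gives $m_0^*\le(1+\tau m_0)^2m_0+\om e$. Iterating, we get
\[
 m_0^*\le\Pi^2\om\Bigl(1+\sum e\Bigr)\le A\om/2 .
\]

\emph{The bound on $m_1$.} Taking $\phi(r)=r$ in~\eqref{e.F} gives
\[
 m_1^*\le m_1+\tau m_0\bigl(2(1+10\delta)m_1-1\bigr)+3e<\infty .
\]
If $\theta>0$, then Lemma~\ref{l.threshold} with $\eta=\delta/2$ and Lemma~\ref{l.compare} give $m_1\le\frac12+\delta$, both at the starting level and at each new one. In the other case, note that $m_1^*\le m_1+3e$ whenever $m_1\le\frac12-5\delta$. The sum of $3e$ over all levels is less than $\delta$, so $m_1$ never exceeds $\frac12-5\delta$.
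\end{proof}

\subsection{Proof of Lemma~\ref{l.main}}

Let $\ell_n$ be the unit of level $n$. Let $O_n$ be the favorable event that all cells of level $n$ in $[-10DK,10DK]^2$ are open, where $K$ and the coordinates are those of level $n$. At a regular level, $\Prob(O_n^c)\le K^3(u+\om^{40})$. By~\eqref{e.sums}, the sum of these probabilities over an epoch is at most $\om^{1-0.6\eps}$.

Suppose that $O_n$ and $O_{n+1}$ hold and $R\ge D\ell_n$. At level $n+1$, the segment from $(2D,D)$ to $(4D,2D)$ is followed. Take a path from the origin over $[0,D\ell_n]$. The joint from its end to the path following that segment has slope between $0.49$ and $0.51$. Lemma~\ref{l.join}, applied at level $n$, gives $R\ge D\ell_{n+1}$. Therefore
\begin{equation}\label{e.perc}
 \{R\ge D\ell_n\}\cap\bigcap_{k\ge n}O_k\subset\{R=\infty\}.
\end{equation}

\emph{Parts 1 and 2.} By Lemma~\ref{l.base}, in either part Lemma~\ref{l.epoch} applies from level $0$. Then~\eqref{e.perc} gives
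\[
 1-\theta\le Dp+C(\log(1/q))^{-1+0.6\eps}\le\eps .
\]
At the end of the epoch with parameter $\om$ we have $\log\ell\le C/\om$. So for $\log n\ge C/\om$, with a larger $C$, the inclusion~\eqref{e.perc} gives $\Prob\{n\le R<\infty\}\le C\om^{1-0.6\eps}$. Taking the smallest such $\om$ proves the tail bound.

\emph{Part 3.} Construct the levels for $p=p_c$. We claim that $m_1\ge\frac12-6\delta$ at the first level of every epoch. Lemma~\ref{l.compare} then finishes the proof, since $\om\to0$.

Suppose that the claim fails at level $n$. For $p$ slightly above $p_c$, construct levels $0,\dots,n$ with the same values of $\om$. As functions of $X$, the bad $X$-blocks, the $X$-barriers and their strengths depend on $q$ but not on $p$. So $u$ is a polynomial in $p$, and $m_0,m_1$ are sums of polynomials over the lengths of barriers. The bound on $U$ makes these sums converge uniformly.

By induction on the level, levels $0,\dots,n$ remain regular for $p$ close to $p_c$. Indeed, Lemma~\ref{l.step} supplies parts 1 and 2 of Condition~\ref{c.reg}, and part 3 persists by continuity. At level $n$ we also keep $m_0<\om$, $\sigma\le0.8\,\delta$ and $m_1<\frac12-6\delta$. Lemma~\ref{l.epoch} now applies from level $n$ and shows that $\bigcap_{k\ge n}O_k$ has positive probability. By~\eqref{e.perc} and the Harris inequality, $\theta(p)>0$. This contradicts $p>p_c$. \qed

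\section{Proof of Lemma~\ref{l.track}}\label{s.track}

Distances are in old blocks. Let $S$ be a $\sigma^*$-segment of the new level, of slope $\rho$ and of length at most $8K\om^{-3}$. Enlarge the rectangle spanned by $S$ by $K/2$ to the left and right, and by $2K$ above and below. Call the result $Q$. Assume that no spoiled new $X$-block lies under $S$. Then the old $X$-walls within $K/2$ of the columns of $Q$ are light and at least $K/2$ apart.

\subsection*{Five likely properties}

Whether an old segment is a trap depends only on the blocks within distance 2 of its two projections. Call the product of these two intervals its \df{zone}. Below, $\lambda$ ranges over $\{t^2,t^{12},t^{22}\}$.
\begin{enumerate}[\upshape 1.]
\item Any two old traps in $Q$ have zones that share a column or a row.
\item At most one $Y$-wall comes within $K$ of the rows of $Q$, and it is light.
\item Every interval of $d$ $X$-blocks of $Q$ has at most $t(1+ud)$ bad ones.
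\item Every interval of at most $4\lambda$ $X$-blocks of $Q$ has a crossing starting in each window of $\lambda t^4$ $Y$-blocks of $Q$.
\item Take any interval of at most $4\lambda$ $Y$-blocks of $Q$ and any window of $\lambda t^4$ $X$-blocks of $Q$. Then some path runs within $4D$ along a segment of slope $1/2$ that spans the interval and starts in the window.
\end{enumerate}
There are at most $\om^{-13}$ candidates for a trap, so property 1 fails with probability at most $\om^{-26}\om^{82}$. Property 2 fails with probability at most $\om^{-8}(V^2+t^{-\beta}V)$. For property 3, split the blocks into $5L$ classes of independent ones and use the Chernoff bound.

For property 4, extend the interval to a clean one of length at most $C\lambda$. This contains at most one wall, which is light. Lemma~\ref{l.X}(a) and~\eqref{e.h} bound the conditional probability of failure in one window by $e^{-t^2/C}$. For property 5, assume property 2. By Lemma~\ref{l.Y}(a), each window offers $t^4/C$ independent trials, each with success probability at least $1/(Ct)$.

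After a union bound, properties 3--5 add at most $e^{-\sqrt t}$ to the failure probability. The total is less than $(\om/2)^{41}$. It remains to show that $S$ is followed when all five properties hold.

\subsection*{Bands}

First we show that one column and two rows meet the zones of all traps in $Q$. This is a Helly-type fact of the kind studied in~\cite{GL}. If the vertical projections of the zones intersect pairwise, one row suffices. Otherwise let $x$ be the least column such that two zones ending no later than $x$ have disjoint vertical projections. One row meets all zones that end before $x$. By property 1, a zone that begins after $x$ meets both of the disjoint projections, so one more row meets all such zones. The column $x$ meets the rest.

Call these three lines, and the $X$-walls meeting the columns of $Q$, \df{obstacles}. Add two more columns as obstacles, one on each side of $S$. Choose them at distance between $K/10$ and $K/3$ from $S$, and at least $K/100$ from the other $X$-obstacles.

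Consider the distance between the two rows, and the distance from the column $x$ to the nearest wall. For one of the three values of $\lambda$, neither lies in $(\lambda,\lambda t^{10}]$. Fix this $\lambda$ and put $w=\lambda t^4$. Merge parallel obstacles at distance at most $\lambda$, and widen the results by $\lambda$ on both sides. We obtain vertical and horizontal \df{bands} of width at most $4\lambda$. Parallel bands are at least $wt^6/2$ apart.

Shift the line of $S$ vertically by at most $K/2$, so that over each vertical band it is at least $t^{40}$ away from both horizontal bands. This is possible because only $C$ vertical bands are relevant, and each excludes at most $Ct^{40}$ shifts. Call the shifted line $S'$.

\subsection*{The path}

Assume $\rho\le1/2$. The other case is the same, with above and below, and left and right, interchanged. We cross the bands in the order in which $S'$ meets them, from the left extra column to the right one. Each crossing will end above $S'$.

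From the end of a crossing, draw a \df{guide}. It has slope $\rho-Ku$ until it meets $S'$, and then runs along $S'$. Before the first band, the guide is $S'$ itself.

If the next band is vertical, use property 4 to cross it starting between $w$ and $2w$ above the guide. If it is horizontal, use property 5, starting between $w$ and $2w$ to the left of the point where the guide reaches the band. In both cases the crossing starts at least $\delta w/4$ and at most $3w$ above the guide.

Let $a_i$ be the height above $S'$ at the end of the $i$th crossing, and $d_i$ the length of the joint before it. Then
\[
 0\le a_i\le(a_{i-1}-Ku\,d_i)_++4w .
\]
As long as $a_i\le t^{28}$, the separation of the bands ensures that they are met in the stated order, and that $d_i\ge wt^5$. Iterating the last inequality gives, for some $j\le i$,
\[
 a_i\le4w(i-j+1)-Ku\,(d_{j+1}+\dots+d_i).
\]
All but five bands contain a bad $X$-block. So property 3 gives
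\[
 i-j+1\le5+t\bigl(2+2u(d_{j+1}+\dots+d_i)\bigr).
\]
Since $8wt\le K$, we conclude that $a_i\le4w(5+2t)\le t^{28}$ for all $i$.

A joint of length $d$ rises by at least $(\sigma+\om^2)d+\delta w/4$, and by at most $d/2+3w$. Segments within distance $D$ of it stay away from all obstacles. So they have no spoiled blocks under them and are not traps. Hence all $\sigma$-segments there of length at most $\om^{-3}$ are followed.

Lemma~\ref{l.join}, with $\lfloor\om^{-3}\rfloor$ in place of $L$, connects consecutive crossings. The resulting path covers the columns of $S$ and stays within $K/2+Ct^{28}\le K$ of it. Thus $S$ is followed at the new level. \qed

\section{Related problems}

Other problems of the same family are surveyed in~\cite{Gr}. Percolation has been proved for clairvoyant scheduling of random walks~\cite{G11,BSS} and for Lipschitz embedding~\cite{BS,G15}. It has also been proved for related models with layered disorder~\cite{Ho,KSV}. Deterministic sequences compatible with random ones are constructed in~\cite{KLSV}. Our walls, barriers, ranks and compound and emerging obstacles descend from~\cite{G04}, and traps from~\cite{G11}. Measuring a block by its exact conditional crossing probability follows~\cite{BS}.

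The closest analogue of Theorem~\ref{t.main}(b) is the jump that Aizenman and Newman~\cite{AN} found in one-dimensional percolation with connection probabilities of order $|x-y|^{-2}$. There too, percolation forces an inequality with a universal constant, and that inequality rules out a small percolation probability.

The critical condition for recursions of the type~\eqref{e.DR} goes back to Collet, Eckmann, Glaser and Martin~\cite{CEGM}. The argument around~\eqref{e.identity} is modeled on the product bound for the critical recursion in~\cite{CDHLS}, adapted to tolerate an inexact coefficient. Similar flows have been derived nonrigorously for disordered bosons~\cite{AKPR} and for the contact process in a fluctuating environment~\cite{VH}.

\section{Conclusions}\label{s.concl}

The main question left open is whether the jump persists along the whole critical curve, in particular at equal densities. Lemma~\ref{l.threshold} holds there. What is missing is a regular starting level, which in our proof comes from the smallness of $q$.

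The analogy with~\eqref{e.DR} also suggests, in view of~\cite{CDDHLS}, that just above $p_c$ the typical blocking distance is $\exp\bigl((p-p_c)^{-1/2+o(1)}\bigr)$, as in a Kosterlitz--Thouless transition. We have not proved this.

\end{document}
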